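\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\de}{\partial}
\newcommand{\bE}{\mathbf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bj}{\mathbf j}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
\newcommand{\cZ}{\mathcal Z}
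\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\TM}{T_{\rm M}}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ax}{ax}
\DeclareMathOperator{\supp}{supp}

\title[Motion of Born-Infeld point charges]{On the motion of point charges\\ in the Born-Infeld theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the time-dependent Born-Infeld equations with $k$ point charges. The charges have no mass of their own, and no law of motion is imposed on them except conservation of the energy and momentum of the field. We first relax the problem and show that every datum of finite energy launches a global measure-valued solution. We then let the Born radius $\eps$ tend to zero and prove that, for natural initial data, the singularities of every such solution obey classical electrodynamics, with inertial mass equal to the electrostatic self-energy. Charges driven by an incoming wave follow the relativistic Lorentz-Dirac equations, in the Landau-Lifshitz form, up to an error $o(\eps)$. This accuracy resolves both the retarded interaction and the radiation reaction. Slow charges follow Newton's equations with Coulomb forces for times of order $\eps^{-1/2}$, up to the first collision.
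\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Maxwell's theory a point charge has infinite energy, and the field that should move it is infinite at the place where it sits. To remove these defects, Born and Infeld \cite{BI} adopted the Lagrangian density
\[
\mathcal L=b^2(1-\mathcal R),\qquad
\mathcal R=\sqrt{1-\frac{|\bE|^2-|\bB|^2}{b^2}-\frac{(\bE\cdot\bB)^2}{b^4}},
\]
where $b>0$, and the vacuum law $\bD=\de\mathcal L/\de\bE$, $\bH=-\de\mathcal L/\de\bB$. The pair $(\bD,\bB)$ ranges over $\R^6$ and determines $\bE$, $\bH$ and the symmetric energy-momentum tensor $T$. The momentum density is $\bD\times\bB$ and the energy density is
\[
T^{00}=e(\bD,\bB)=b^2\Bigg(\sqrt{1+\frac{|\bD|^2+|\bB|^2}{b^2}+\frac{|\bD\times\bB|^2}{b^4}}-1\Bigg).
\]
Their programme had two parts. First, a particle should be nothing more than a singularity of the field, with finite energy. Second, this energy should be the inertial mass of the particle, and the equations of motion should follow from the laws of the field.

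The first part belongs to electrostatics. A charge $q$ at rest at the origin generates Born's solution
\begin{equation}\label{born}
\bD_*=\frac{q\,x}{4\pi|x|^3},\qquad \bE_*=\kappa\,\bD_*,\qquad \kappa=\big(1+|\bD_*|^2/b^2\big)^{-1/2}.
\end{equation}
Its energy density $e_*=e(\bD_*,0)$ has the finite integral
\begin{equation}\label{mass}
m(q)=c_0\,|q|^{3/2}b^{1/2},\qquad c_0=\frac1{\sqrt{4\pi}}\int_0^\infty\big(\sqrt{1+r^4}-r^2\big)\,dr .
\end{equation}
Several point charges were considered by Kiessling \cite{K12}. For general charge distributions, Bonheure, d'Avenia and Pomponio \cite{BDP} obtained the potential as the minimizer of a convex functional and, building on \cite{BS}, gave conditions under which it solves the field equation. The static theory has since been developed much further, see \cite{BCF,BIa,BIMM,DM}. In all these works the charges are held in place.

\medbreak

This paper is about the second part. Given $q_1,\dots,q_k\in\R\setminus\{0\}$, we look for fields on $[0,\infty)\times\R^3$ and curves $x_i(t)$, with $|\dot x_i|\le1$, such that
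\begin{equation}\label{MBI}\tag{$\mathcal{MBI}$}
\left\{
\begin{array}{ll}
\de_t\bB+\curl\bE=0, & \dv\bB=0,\\[1mm]
\de_t\bD-\curl\bH=-\sum_i q_i\dot x_i\,\delta_{x_i},\qquad & \dv\bD=\sum_i q_i\,\delta_{x_i},\\[1mm]
\de_\mu T^{\mu\nu}=0 .
\end{array}\right.
\end{equation}
The last equation follows from the others where the fields are smooth. Across the world lines it is an additional condition, which says that all the energy and momentum belong to the field. It has been proposed as the law of motion since the work of Pryce \cite{Pr}; see also Feenberg \cite{Fe}, Dirac \cite{D60} and Chru\'sci\'nski \cite{Ch}. Neither a mass nor a force appears in \eqref{MBI}.

The arguments in those papers are formal. The system is quasilinear and degenerates at the charges, whose positions are unknown. Without charges, small data give global smooth solutions \cite{Spe}. With charges, Kiessling \cite{K19} extracts a force from momentum conservation under regularity conditions which he verifies for a linear higher-order theory and presumes for \eqref{MBI}; see also the survey \cite{Pe}. We know of no published proof that Born-Infeld charges obey the Lorentz force law, even at leading order.

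\medbreak

We first relax the problem. A \emph{relaxed solution} (Definition \ref{def:rel}) satisfies all the equations in \eqref{MBI} exactly, in the sense of distributions, but its fields may be averages of states that obey the vacuum law. Every weak solution of finite energy is a relaxed solution. Away from the charges, relaxed solutions have the weak-strong uniqueness property (Proposition \ref{pr:ws}).

\begin{theorem}\label{th:ex}
Let $x_1^0,\dots,x_k^0\in\R^3$, and let $\bD^0,\bB^0$ satisfy
\[
e(\bD^0,\bB^0)\in L^1(\R^3),\qquad \dv\bD^0=\sum_iq_i\delta_{x_i^0},\qquad \dv\bB^0=0 .
\]
Then \eqref{MBI} has a relaxed solution on $[0,\infty)\times\R^3$ with these initial data.
\end{theorem}

Classical electrodynamics should emerge when the Born radius is small. We therefore fix the charges and distinct initial positions $x_i^0$, and set
\[
b=\eps^{-2},\qquad m_i=m(q_i)=M_i/\eps,\qquad M_i=c_0|q_i|^{3/2}.
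\]
A field of size $1/\eps$ then produces accelerations of order one. Let $f=\bE_f+\ii\bB_f$ be a smooth solution of the source-free Maxwell equations with $f(0,\cdot)\in C^\infty_c(\R^3\setminus\{x_1^0,\dots,x_k^0\})$. As initial data we take the Coulomb field of the charges together with the wave $f/\eps$:
\begin{equation}\label{data}
\bD^0+\ii\bB^0=\bD_C+\frac{f(0,\cdot)}\eps,\qquad \bD_C(x)=\sum_i\frac{q_i(x-x_i^0)}{4\pi|x-x_i^0|^3}.
\end{equation}

To describe the expected motion, let $z_i(\tau)$ be the Lorentz trajectory in proper time,
\begin{equation}\label{lorentz}
z_i(\tau)=(\tau,x_i^0)\quad\hbox{for }\tau\le0,\qquad
M_i\ddot z_i^\mu=q_if^{\mu\nu}(z_i)\,\dot z_{i\nu}\quad\hbox{for }\tau\ge0,
\end{equation}
and let $F_i$ be the retarded Li\'enard-Wiechert field of the charge $q_i$ moving along $z_i$. Let $\hat z_i$ have the same initial position and velocity as $z_i$ and solve
\begin{equation}\label{LD}
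m_i\ddot{\hat z}_i^\mu=q_i\Big[\frac1\eps f^{\mu\nu}(\hat z_i)+\sum_{j\ne i}F_j^{\mu\nu}(z_i)
+\frac{q_i}{6\pi}\big(\dot z_i^\mu\dddot z_i^{\,\nu}-\dddot z_i^{\,\mu}\dot z_i^\nu\big)\Big]\dot{\hat z}_{i\nu}.
\end{equation}
These are the Lorentz-Dirac equations \cite{D38}, with the two small terms evaluated along \eqref{lorentz} in the manner of Landau and Lifshitz. We write the curve $\hat z_i$ as a graph $(t,\hat x_i^\eps(t))$. Our main result is proved in Section \ref{se:wave}.

\begin{theorem}\label{th:LD}
Assume that no two of the trajectories \eqref{lorentz} meet for $0\le t\le t_*$. For each $\eps$, take any relaxed solution of \eqref{MBI} with the data \eqref{data}, and let $x_i^\eps$ be its curves. Then, as $\eps\to0$,
\[
\max_i\ \sup_{0\le t\le t_*}|x_i^\eps(t)-\hat x_i^\eps(t)|=o(\eps).
\]
Moreover $\bE+\ii\bB-f/\eps$ and $\bD+\ii\bH-f/\eps$ converge to $\sum_iF_i$, in total variation, on every compact subset of $[0,t_*]\times\R^3$ that avoids the curves $z_i$.
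\end{theorem}

The last two terms of \eqref{LD} displace the trajectories by an amount of order $\eps$. Hence the theorem identifies the mass, the retarded interaction and the radiation reaction with its coefficient. No renormalization is made. The wave $f$ need not be small, and the charges may reach relativistic speeds.

Without a wave, the mutual forces need a time of order $\eps^{-1/2}$ to move the charges by a distance of order one. We treat this regime in Section \ref{se:slow}. Put
\[
\mathcal V(x)=\sum_{i<j}\frac{q_iq_j}{4\pi|x_i-x_j|},\qquad \mathcal H(x,v)=\sum_i\frac{M_i}2|v_i|^2+\mathcal V(x).
\]

\begin{theorem}\label{th:NC}
Let $\xi=(\xi_1,\dots,\xi_k)$ solve Newton's equations
\[
M_i\xi_i''=-\nabla_i\mathcal V(\xi),\qquad \xi_i(0)=x_i^0,\quad \xi_i'(0)=v_i,
\]
without collisions on $[0,s_*]$. For each $\eps$, take any relaxed solution of \eqref{MBI} with charges initially at $x_i^0$, and assume that the data satisfy
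\begin{equation}\label{prep}
\int_{\R^3}e(\bD^0,\bB^0)\,dx\le\sum_im_i+\mathcal H(x^0,v)+o(1),\qquad
\sqrt\eps\,\bD^0\times\bB^0\to\sum_iM_iv_i\,\delta_{x_i^0}
\end{equation}
in distributions. Then $x_i^\eps(s/\sqrt\eps)\to\xi_i(s)$ uniformly on $[0,s_*]$.
\end{theorem}

Such data exist for all $v_1,\dots,v_k$ (Remark \ref{rem:data}). In particular, two opposite Born-Infeld charges can follow a Kepler ellipse for any prescribed number of revolutions.

\medbreak

Effective equations of motion have been derived for other models. For rigid extended charges with a bare mass, the Landau-Lifshitz and Coulomb dynamics are due to Kunze and Spohn, see \cite{Spo}. Long and Stuart \cite{LS} obtained the Lorentz force law for Klein-Gordon-Maxwell solitons. Gralla, Harte and Wald \cite{GHW} obtained the radiation reaction from conservation of energy and momentum, in a scaling equivalent to ours. They assume a family of smooth solutions with a prescribed expansion in $\eps$. Here we assume nothing about the solution after the initial time.

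The proofs use no regularity of the field. They rest on writing the fields and $T$ as Hermitian forms on a quadric cone in $\CC^5$. The energy in excess of Born's solution then becomes an exact square, which we study in Section \ref{se:static}. This parametrization is related to Schr\"odinger's complex formulation \cite{Sc} and to the auxiliary fields of \cite{RT}. Treating the densities of energy and momentum as independent unknowns is Brenier's idea \cite{Br}; see \cite{Se,MP,Du} for the resulting convexity. Measure-valued solutions with concentrations come from \cite{DPM}, and their weak-strong uniqueness from \cite{BDS}. Removing a defect measure by an energy inequality is familiar from vortex dynamics \cite{Je,Li}, and the dominant energy condition is used for the motion of small bodies in \cite{GW}. The final step, the flux through a thin tube, is Dirac's computation \cite{D38}.

\medbreak

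We use the following notation. The Minkowski metric $g$ has signature $(-+++)$. Greek indices run from $0$ to $3$, and the indices $l,p$ from $1$ to $3$. The four-current of the charges is $J=(\rho,\bj)$. The product $V\cdot V'$ on $\CC^d$ is bilinear, and $B_r$ is the open ball of radius $r$ about $0$. Constants $C$ and terms $O(\cdot)$ are uniform in $\eps$ and in the radius $\vr$ used below. We write $C_\vr$ and $O_\vr(\cdot)$ when they may depend on $\vr$.

\section{A relaxed formulation via measure-valued fields}\label{se:rel}

\subsection{A quadratic form of the vacuum law}

We identify an antisymmetric tensor $F$ with the vector $\bE+\ii\bB\in\CC^3$, where $F^{0l}=\bE_l$ and $F^{lp}v_p=(v\times\bB)_l$. Similarly $G=\bD+\ii\bH$. Up to sign, $\ii F$ is the dual tensor. The first two lines of \eqref{MBI} read $\de_\lambda(\ii F)^{\nu\lambda}=0$ and $\de_\lambda G^{\nu\lambda}=J^\nu$. Proper orthochronous Lorentz transformations act on $\CC^3$ complex linearly and preserve $V\cdot V$. Maxwell's tensor is
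\[
\TM^{00}(V)=\tfrac12|V|^2,\qquad \TM^{0l}(V)=\tfrac12\Im(\bar V\times V)_l,\qquad
\TM^{lp}(V)=\tfrac12|V|^2\delta_{lp}-\Re(V_l\bar V_p).
\]
Consider the cone
\[
\cZ=\big\{Z=(V,\alpha,\beta)\in\CC^3\times\CC\times\CC \mid V\cdot V=b^2(\beta^2-\alpha^2),\ \Re(\bar\alpha\beta)\ge0\big\}.
\]
We put $\gamma=(\beta+\alpha)/2$ and $\theta=(\beta-\alpha)/2$, so that $\Re(\bar\alpha\beta)=|\gamma|^2-|\theta|^2$, and we define
\begin{equation}\label{forms}
F=\bar\alpha V,\qquad G=\bar\beta V,\qquad T=\TM(V)-2b^2|\theta|^2g .
\end{equation}
These formulas are covariant, with $\alpha$ and $\beta$ scalars. Like every tensor $\TM(V)-cg$ with $c\ge0$, $T$ satisfies the dominant energy condition. In particular $|T^{\mu\nu}|\le T^{00}$ in every inertial frame.

\begin{lemma}\label{le:param}
The points of $\cZ$ with $\Re(\bar\alpha\beta)=1$, taken up to a phase, correspond bijectively through \eqref{forms} to the states $(F,G,T)$ of the Born-Infeld theory.
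\end{lemma}

\begin{proof}
Choose the phase so that $\alpha>0$. Then $V=(\bE+\ii\bB)/\alpha$ and $\beta=(1+\ii\sigma)/\alpha$ with $\sigma$ real. The equation of the cone is equivalent to $\sigma=\bE\cdot\bB/b^2$ and $\alpha^2=\mathcal R$. Hence $G=(1-\ii\sigma)F/\mathcal R$, which is the vacuum law. The Born-Infeld tensor $G^{\mu\lambda}F^\nu{}_\lambda+\mathcal Lg^{\mu\nu}$ and the tensor in \eqref{forms} both differ from $\TM(F)/\mathcal R$ by a multiple of $g$. Both have the $00$ component $(b^2+|\bB|^2)/\mathcal R-b^2$, so they coincide.
\end{proof}

Let $\Lambda$ be a nonnegative Radon measure on $\R^3\times\{Z\in\cZ\mid|Z|=1\}$. If $\varphi(x,Z)$ is homogeneous of degree two in $Z$, we denote by $\langle\varphi\rangle$ the projection of $\varphi\Lambda$ on $\R^3$.

\begin{definition}\label{def:rel}
Let the data be as in Theorem \ref{th:ex}. A \emph{relaxed solution} consists of $1$-Lipschitz curves $x_i$ with $x_i(0)=x_i^0$ and a measurable family $(\Lambda_t)_{t>0}$ of such measures, with these properties:
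\begin{enumerate}[label=(\roman*)]
\item $\langle\Re(\bar\alpha\beta)\rangle$ is the Lebesgue measure for a.e.\ $t$;
\item the total mass of $\langle T^{00}\rangle$ is essentially bounded in $t$;
\item $\langle F\rangle,\langle G\rangle,\langle T\rangle$ solve \eqref{MBI} in distributions, with the initial values $\bD^0$, $\bB^0$, $e(\bD^0,\bB^0)$ and $\bD^0\times\bB^0$ for $\bD$, $\bB$, $T^{00}$ and $(T^{0l})$.
\end{enumerate}
\end{definition}

A weak solution $Z(t,x)$ of finite energy gives the relaxed solution $\Lambda_t=|Z|^2\delta_{Z/|Z|}\,dx$. By (ii) and a cut-off at infinity, every relaxed solution conserves the total energy.

From now on we drop the brackets and compute as if $Z$ were a function. Thus $\int\varphi\,dx$ means $\int\varphi\,d\Lambda_t$, and $\|\cdot\|_2$ is the norm of $L^2(\Lambda_t)$. In view of (i), a term that does not contain $Z$ is understood to be multiplied by $\Re(\bar\alpha\beta)$. For instance $|\gamma|^2=1+|\theta|^2$.

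\subsection{The existence of relaxed solutions}

In the rest of this section $b=1$, as we may assume after dividing fields and charges by $b$. Let $[\bP]$ be the matrix of $x\mapsto\bP\times x$. We write real antisymmetric $5\times5$ matrices as
\[
\{\bP,\bB,\bD,c\}=\begin{pmatrix}[\bP]&\bB&\bD\\-\bB^{T}&0&c\\-\bD^{T}&-c&0\end{pmatrix},
\qquad \ax\{\bP,\bB,\bD,c\}=\bP,\qquad \sN:\sU=\tfrac12\tr(\sN^T\sU).
\]
For a real symmetric matrix field $\sS$, let $\curl\sS$ be obtained by taking the curl of the first three entries of each column and replacing the last two by zero. Put $\mathcal C\sS=\curl\sS-(\curl\sS)^T$.

For $\hat Z=(V,\alpha,-\ii\beta)$, the equation of the cone is $\hat Z\cdot\hat Z=0$. Write $\hat Z\hat Z^*=\sS+\ii\sU$ with $\sS,\sU$ real, and let $h=\frac12\tr\sS$ and $\bP=(T^{0l})$. By \eqref{forms},
\[
\sU=\{\bP,\bB,\bD,1\},\quad h=1+T^{00},\quad \sS_{l4}=\bE_l,\quad \sS_{l5}=-\bH_l,\quad T^{lp}=(|V|^2-T^{00})\delta_{lp}-\sS_{lp}.
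\]
Hence the evolution equations in \eqref{MBI} become
\begin{equation}\label{matrix}
\de_th+\dv\bP=0,\qquad \de_t\sU+\mathcal C\sS=\{\nabla h,0,-\bj,0\}.
\end{equation}
Since $\hat Z$ is orthogonal to its conjugate, a single state also satisfies $\sS=|\sU|:=(-\sU^2)^{1/2}$. We need two algebraic facts.

\begin{lemma}\label{le:id}
Let $\sM=\sS+\ii\sU$ be a Hermitian matrix field with $\sU=\{\bP,\bB,\bD,1\}$. Let $\sN=\{v,n',n,c\}$ be constant and put $\sA=1-\ii\sN$. Then
\[
\dv\ax\Im(\sA\sM\sA)=\dv\bP-\sN:\mathcal C\sS+\sN:(v\cdot\nabla)\sU-(v\cdot n')\dv\bB-(v\cdot n)\dv\bD .
\]
\end{lemma}

\begin{proof}
We have $\Im(\sA\sM\sA)=\sU-(\sN\sS+\sS\sN)+\sN\sU\sN^T$. Writing out components gives $\dv\ax(\sN\sS+\sS\sN)=\tr(\sN^T\curl\sS)=\sN:\mathcal C\sS$. Next, the identities $[v][\bP][v]^T=(v\cdot\bP)[v]$ and $yx^T-xy^T=[x\times y]$ give
\[
\ax(\sN\sU\sN^T)=(v\cdot\bP)v+n'\times(v\times\bB)+n\times(v\times\bD)+n\times n' .
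\]
It remains to expand the double cross products and take the divergence.
\end{proof}

\begin{lemma}\label{le:hull}
If $\sU=\{\bP,\bB,\bD,1\}$ and $c\ge0$, then $|\sU|+\ii\sU+c\operatorname{diag}(1,1,1,0,0)$ is a sum of eleven matrices $\hat Z\hat Z^*$ with $Z\in\cZ$.
\end{lemma}

\begin{proof}
The range of $\mathsf C=(|\sU|+\ii\sU)^{1/2}$ is the positive spectral subspace of $\ii\sU$, and its conjugate is the negative one. So every vector $\hat Z=\mathsf C\xi$ satisfies $\hat Z\cdot\hat Z=0$. As a Hermitian form in $\xi$, the quantity $\Re(\bar\alpha\beta)$ has trace $\sU_{45}=1$. Let $\xi_1,\dots,\xi_5$ be the unitary discrete Fourier transform of an orthonormal eigenbasis of this form. The form equals $1/5$ on each of them. Thus their images under $\mathsf C$ come from $\cZ$, and the corresponding five matrices add up to $\mathsf C^2$. The diagonal term is obtained from the six vectors with $\alpha=\beta=0$ and $V=\frac12\sqrt c\,(\mathbf e_l\pm\ii\mathbf e_p)$, $l<p$, where $(\mathbf e_l)$ is the standard basis.
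\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ex}]
We regard $h$ and $\sU$ as independent unknowns and add viscosity. By Lemma \ref{le:hull}, the point is to preserve the convex constraint $h\ge\Psi_0(\sU):=\frac12\tr|\sU|$.

\medbreak
\noindent{\it Step 1: the approximating system.} For $\sigma\in(0,1)$ define
\[
\sS_\sigma=(\sigma^2-\sU^2)^{1/2},\qquad
\Psi_\sigma=\tfrac12\tr\big(\sS_\sigma-\sigma\log(\sS_\sigma+\sigma)\big),\qquad
\sN=\sU(\sS_\sigma+\sigma)^{-1}=:\{v,n',n,c\}.
\]
These are built from scalar functions of the Hermitian matrix $\ii\sU$. They are smooth and globally Lipschitz, the first two uniformly in $\sigma$. The function $\Psi_\sigma$ is convex, $d\Psi_\sigma=\sN:d\sU$, and $\Psi_\sigma\to\Psi_0$ locally uniformly. The operator norm of $\sN$ is at most $1$, so $|v|,|n|\le1$. Let $\Gamma_\sigma$ be a smooth $1$-Lipschitz function which vanishes on $(-\infty,0]$ and is within $\sigma$ of the positive part.

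Let $\psi\ge0$ be a mollifier supported in $B_1$, and let $\tilde\psi\in C_c^\infty$ satisfy $\tilde\psi\ge\psi+|\nabla\psi|$. For $\ell\in(0,1)$ put $\psi_\ell=\ell^{-3}\psi(\cdot/\ell)$, and likewise $\tilde\psi_\ell$. Define
\begin{gather*}
\rho_i=q_i\psi_\ell(x-x_i),\qquad \rho=\sum_i\rho_i,\qquad \bj=\sum_i\rho_i\dot x_i+\ell^2\nabla\rho,\qquad n_i=\int\psi_\ell(x-x_i)\,n\,dx,\\
K=\sum_i\rho_i(n_i-n),\qquad K^0=\sum_i\Big(\rho_i(n_i-n)\cdot\dot x_i+\ell|q_i|\tilde\psi_\ell(x-x_i)\Big).
\end{gather*}
With $\eta=h-\Psi_\sigma(\sU)$, we solve
\begin{equation}\label{approx}
\left\{\begin{array}{l}
(\de_t-\ell^2\Delta)h+\dv\bP=K^0,\\[1mm]
(\de_t-\ell^2\Delta)\sU+\mathcal C\sS_\sigma=\big\{\nabla h-\tfrac43\nabla\Gamma_\sigma(\eta)+K,\,0,\,-\bj,\,0\big\},\\[1mm]
\dot x_i=\operatorname{sgn}(q_i)\,n_i\,(|n_i|^2+\ell^2)^{-1/2}.
\end{array}\right.
\end{equation}
The initial values are $x_i^0$ and the convolutions with $\psi_\ell$ of the pair $(h,\sU)$ given by the data. These are bounded with all their derivatives, and they satisfy $h\ge\Psi_0(\sU)$ by Jensen's inequality.

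All nonlinear terms are globally Lipschitz in the supremum norm and carry at most one derivative. Duhamel's formula therefore gives a global smooth solution. On bounded time intervals, its derivatives are bounded, and $(h,\sU)$ is bounded and H\"older continuous uniformly in $\sigma$. The functions $\dv\bB$ and $\dv\bD-\rho$ solve the heat equation with zero data, so they vanish. Each $\rho_i(n_i-n)$ has zero integral, bounded mass and support in a ball of radius $\ell$. Hence, at every time,
\begin{equation}\label{Ksmall}
\Big|\int K\varphi\,dx\Big|+\Big|\int K^0\varphi\,dx\Big|\le C\ell\,\|\varphi\|_{C^1}.
\end{equation}

\medbreak
\noindent{\it Step 2: the constraint.} For $\sM=\sS_\sigma+\ii\sU$ and $\sA=1-\ii\sN$ we have $(\sM+\sigma)\sA=2\sigma$. Differentiating gives $\sA(\de_l\sM)\sA=2\ii\sigma\,\de_l\sN$. We apply Lemma \ref{le:id} with $\sN$ frozen at a point and get
\[
\dv\bP-\sN:\mathcal C\sS_\sigma=2\sigma\dv v-v\cdot\nabla\Psi_\sigma(\sU)+(v\cdot n)\rho .
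\]
Since $\Psi_\sigma$ is convex, \eqref{approx} implies that, on the set $\{\eta<0\}$,
\begin{align*}
(\de_t-\ell^2\Delta+v\cdot\nabla)\eta+2\sigma\dv v&\ge K^0-v\cdot K+n\cdot(\bj-\rho v)\\
&=\sum_i\Big(\rho_i\,n_i\cdot(\dot x_i-v)+\ell^2n\cdot\nabla\rho_i+\ell|q_i|\tilde\psi_\ell(x-x_i)\Big).
\end{align*}
The choice of $\dot x_i$ gives $\rho_in_i\cdot\dot x_i\ge|\rho_i|(|n_i|-\ell)$. So the last sum is nonnegative, by the choice of $\tilde\psi$. Let $\phi(x)=\exp(-\sqrt{1+|x|^2})$ and $\eta_-=\max(-\eta,0)$. Multiplying by $\eta_-\phi$, integrating by parts and absorbing the terms with $\nabla\eta_-$, we obtain
\[
\frac d{dt}\int\eta_-^2\phi\,dx\le C_\ell\Big(\int\eta_-^2\phi\,dx+\sigma^2\Big).
\]

Now let $\sigma\to0$ along a subsequence, with $\ell$ fixed. The functions $h,\sU,x_i$ converge locally uniformly, while $K,K^0,\dot x_i$ converge weakly$^*$. By Gronwall's lemma, the limit satisfies $\eta=h-\Psi_0(\sU)\ge0$. Put
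\[
\sS=|\sU|+\tfrac23\eta\operatorname{diag}(1,1,1,0,0).
\]
Then $\frac12\tr\sS=h$ and $\mathcal C\sS=\mathcal C|\sU|+\{\frac43\nabla\eta,0,0,0\}$. Thus $\sS+\ii\sU$ solves \eqref{matrix}, up to the viscous terms and to sources that obey \eqref{Ksmall}. By Lemma \ref{le:hull} and a measurable selection, it equals $\langle\hat Z\hat Z^*\rangle$ for a family of measures $\Lambda^\ell_t$.

\medbreak
\noindent{\it Step 3: the limit $\ell\to0$.} The representation just obtained gives $|\bP|\le h-1$. We test the equation for $h$ with $\phi(x/L)$, apply Gronwall's lemma and let $L\to\infty$. This yields
\[
\int(h-1)(t,x)\,dx\le\int e(\bD^0,\bB^0)\,dx+C\ell t .
\]
Since $\langle|Z|^2\rangle=2h$, the measures $\Lambda_t^\ell$ have locally bounded mass, locally uniformly in $t$. Along a subsequence, $\Lambda^\ell_t\,dt\wto\Lambda_t\,dt$, the curves converge locally uniformly, and their velocities converge weakly$^*$. The equations are linear in the measure, and the additional terms tend to zero in distributions. The limit is therefore a relaxed solution.
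\end{proof}

\subsection{Agreement with classical solutions}

The next result is not used later, but it shows that the relaxation loses nothing where a smooth solution exists.

\begin{proposition}\label{pr:ws}
Assume that the base of the cone $\mathcal K=\{|x-\bar x|\le L-3t,\ 0\le t\le t_1\}$ contains no charge, and that the data launch a $C^1$ solution in $\mathcal K$. Then every relaxed solution with these data coincides with it in the interior of $\mathcal K$.
\end{proposition}

\begin{proof}
Given a Born-Infeld state $Z'$, with associated pair $(h',\sU')$, let $\sN=\sU'/h'$, $v=\ax\sN$ and $\sA=1-\ii\sN$. The eigenvalues of $\sA$ are $0,1,1,1,2$, and its kernel is $\CC\hat Z'$. For $Z\in\cZ$ put
\[
\eta(Z|Z')=\tfrac12\hat Z^*\sA\hat Z=h-\sN:\sU,\qquad \Phi(Z|Z')=v\,\eta+\ax\Im(\sA\hat Z\hat Z^*\sA).
\]
Then $|\Phi|\le3\eta$. If $Z'$ is constant, \eqref{matrix} and Lemma \ref{le:id} give $\de_t\eta+\dv\Phi=0$ for any solution, away from the charges.

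Now let $Z'(t,x)$ be the classical solution. The relaxed solution satisfies $\de_t\eta+\dv\Phi=\mathcal Q$, where $\mathcal Q$ is the Hermitian form $\de_t\eta(Z|Z')+\dv\Phi(Z|Z')$ computed at fixed $Z$. As functions of two Born-Infeld states, $\eta$ and $\Phi$ vanish to second order on the diagonal. They are therefore symmetric up to terms of third order. Exchanging $Z$ and $Z'$ in the definition of $\mathcal Q$ gives zero, by the conservation law above. So $\mathcal Q$ vanishes to second order at $Z=Z'$. By homogeneity and compactness, $|\mathcal Q|\le C\eta$ on $\cZ$. Gronwall's lemma gives $\eta=0$ in $\mathcal K$, so $\Lambda_t$ is carried by the multiples of $Z'$. Condition (i) of Definition \ref{def:rel} fixes the normalization.
\end{proof}

\section{The energy near a point charge}\label{se:static}

From now on $b=\eps^{-2}$, with $\eps$ small. Given a bounded field $f$ with values in $\CC^3$, we subtract the wave $f/\eps$ in a covariant way by setting
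\[
w=(W,w_4)=\big(V-\gamma f/\eps,\ 2b\theta\big)\in\CC^4,\qquad \cT(w)=\TM(W)-\tfrac12|w_4|^2g .
\]
The tensor $\cT$ satisfies the dominant energy condition, $\cT^{00}=\frac12|w|^2$, and $\cT=T$ where $f=0$. We have
\begin{equation}\label{gb}
|\gamma|^2=1+\tfrac14\eps^4|w_4|^2,\qquad |\beta|^2\le2+\eps^4|w_4|^2 .
\end{equation}
The equation of the cone reads $2\gamma w_4=(\gamma f+\eps W)\cdot(\gamma f+\eps W)$. We multiply it by $\bar\gamma/\gamma$, noting that $w_4=0$ if $\gamma=0$, and obtain
\begin{equation}\label{w4}
\big|\bar\gamma w_4-\tfrac12f\cdot f\big|\le C\big(\eps|\gamma||w|+\eps^2|w|^2\big)\le C\sqrt\eps\,(1+\eps|w|^2).
\end{equation}
Moreover $F=\bar\gamma V-\bar\theta V$, $G=\bar\gamma V+\bar\theta V$ and
\begin{equation}\label{pol}
\bar\theta V/\eps=\tfrac12\eps\,\bar w_4W+\tfrac12\bar w_4\gamma f .
\end{equation}
It follows that
\begin{equation}\label{FG}
|F-f/\eps-\bar\gamma W|+|G-f/\eps-\bar\gamma W|\le C\eps\,(1+\eps|w|^2).
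\end{equation}

We now work at one instant, in a ball $B_{r_0}$ centred at a charge $q$, and write $r=|x|$. With the notation \eqref{born}, and the convention $\bE_*(0)=0$, $\kappa(0)=1$, put
\[
w_*=\big(\bE_*,\,b(1-\kappa)\big)\in\R^4,\qquad u=w-\beta w_*,\qquad
X=\frac12\int_{B_{r_0}}|u|^2dx,\qquad \Xi=\big(\eps(1+X)\big)^{1/6}.
\]
For Born's solution $u=0$ and $|\beta|^2=1/\kappa$. We shall use that
\begin{equation}\label{wstar}
|w_*|^2=2b^2(1-\kappa)=2\kappa e_*\le C(r+\eps)^{-4},\qquad 1/\kappa\le1+C\eps^2/r^2 .
\end{equation}
The next lemma says that $X$ is the energy in excess of Born's solution, and that it controls the field in the core of the particle.

\begin{lemma}\label{le:core}
Consider a measure $\Lambda$ over $B_{r_0}$ which satisfies (i) of Definition \ref{def:rel}. Assume that
\[
\dv\bD=q\delta_0,\qquad \dv\Re f=0,\qquad \|f\|_{C^1}\le C_0,\qquad \|w\|_2^2\le C_0/\eps .
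\]
Then, with constants that depend only on $q,r_0,C_0$, we have $\Xi\le C$ and:
\begin{enumerate}[label=(\roman*)]
\item $\big|\int\chi\,(\frac12|w|^2-e_*-\frac12|u|^2)\,dx\big|\le C\Xi$ for every radial Borel function $\chi:B_{r_0}\to[0,1]$, and the integral vanishes if $f=0$;
\item $\eps\int\big||\beta|^2-\kappa^{-1}\big|\,|w_*|^2dx+\eps\int\big|ww^*-\kappa^{-1}w_*w_*^T\big|\,dx\le C\Xi$;
\item $\int_{B_\vr}r\,\big|ww^*-\kappa^{-1}w_*w_*^T\big|\,dx\le C(\Xi+\sqrt{\vr X}+\vr X)$ for $\eps\le\vr\le r_0$;
\item $\big|\eps\int\varphi\,\bar w_4W\,dx\big|\le C\Xi\,\|\varphi\|_{C^1}$;
\item $\int|\gamma||w|\,dx\le C(1+\sqrt X)$ and $\int_{r\ge\vr}|w-u|^2dx\le C_\vr$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{gb}, for every bounded function $\varphi(x)\ge0$,
\begin{equation}\label{beta}
\int\varphi\,(|\beta|^2+|\gamma|^2)\,dx\le C\int\varphi\,dx+C\eps^3\sup\varphi .
\end{equation}
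Together with \eqref{wstar}, this gives (v) and $\|\beta w_*\|_2^2\le C/\eps$. Hence $X\le C/\eps$ and $\Xi\le C$.

We expand $|u|^2$, using $\Re(\bar\beta w_4)=b(|\beta|^2-1)$, $\bar\beta\gamma=1+\bar\theta\beta$ and $e_*=\bE_*\cdot\bD_*-b^2(1-\kappa)$. The result is the identity
\begin{equation}\label{square}
\tfrac12|w|^2-e_*-\tfrac12|u|^2=\bE_*\cdot\big(\bD-\bD_*-\Re f/\eps\big)-\tfrac12\eps\Re\big(\bar w_4\beta\,\bE_*\cdot f\big).
\end{equation}
The vector measure in the first bracket is divergence free. If $\chi$ is radial, smooth and compactly supported in $\{0<r<r_0\}$, then $\chi\bE_*$ is the gradient of a test function. So the first term on the right has zero integral against $\chi$. This term is a finite measure which does not charge the origin, so the same is true for every bounded radial Borel $\chi$. The last term has mass at most $C\eps\|w\|_2\|\beta w_*\|_2\le C$. This proves (i) when $f=0$, and in general it proves (i) with $C$ in place of $C\Xi$.

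We claim that
\begin{equation}\label{key}
\int\frac{\big||\beta|^2-\kappa^{-1}\big|}{(r+\eps)^3}\,dx\le C\Xi .
\end{equation}
Let $0<\sigma\le1$. Since $u_4=b(\kappa\beta-\alpha)$, we have $|\beta|^2-\kappa^{-1}=\eps^2\kappa^{-1}\Re(\bar u_4\beta)$. By \eqref{wstar} and \eqref{beta}, the region $r\ge\sigma\eps$ contributes at most
\[
C\sigma^{-2}\eps^2\sqrt X\,\big\|\beta(r+\eps)^{-3}\big\|_2\le C\sigma^{-2}\sqrt{\eps X}.
\]
By \eqref{gb}, \eqref{wstar} and the weak form of (i), the region $r<\sigma\eps$ contributes at most
\[
\eps^{-3}\int_{B_{\sigma\eps}}\big(2+\kappa^{-1}+\eps^4|w|^2\big)dx\le C\sigma+C\eps(1+X).
\]
The choice $\sigma=\min(1,\Xi)$ gives \eqref{key}.

Next, $w=\beta w_*+u$ implies
\[
\big|ww^*-\kappa^{-1}w_*w_*^T\big|\le\big||\beta|^2-\kappa^{-1}\big|\,|w_*|^2+2|\beta w_*||u|+|u|^2 .
\]
Also $\int_{B_\vr}r^2|\beta w_*|^2dx\le C\vr$ by \eqref{beta}. So (ii) and (iii) follow from \eqref{key} and the Cauchy-Schwarz inequality.

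For the same reason, both $\eps\bar w_4W$ and $\eps\bar w_4\beta\bE_*$ are within $C\Xi$, in $L^1$, of the function $\eps\kappa^{-1}b(1-\kappa)\bE_*$. This function is odd. Its integral against $\chi\varphi$, with $\chi$ as in (i), is therefore at most $C\|\varphi\|_{C^1}\,\eps\int re_*\,dx\le C\|\varphi\|_{C^1}\,\eps|\log\eps|$. This proves (iv) and, by \eqref{square}, completes the proof of (i).
\end{proof}

\section{The motion of $k$ point charges in an incoming wave}\label{se:wave}

In this section we prove Theorem \ref{th:LD}. The wave has energy of order $\eps^{-2}$ and each particle has energy of order $\eps^{-1}$, while the effects we are looking for are of order one. We remove the two large contributions in turn.

\subsection{Subtraction of the wave}

For antisymmetric tensors, put $(F\circ F')^{\mu\nu}=F^{\mu\lambda}F'^\nu{}_\lambda$. We define
\[
\Theta=T-\eps^{-1}\big(G\circ f+(\ii F)\circ(\ii f)\big)+\eps^{-2}\TM(f)-\omega g,\qquad \omega=\tfrac18|f\cdot f|^2 .
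\]
The term $\omega g$ accounts for the interaction of the wave with itself. The tensor $\Theta$ need not be symmetric.

\begin{lemma}\label{le:theta}
We have
\begin{equation}\label{theta}
\Theta^{\mu\nu}=\cT^{\mu\nu}(w)+\omega g^{\mu\nu}+R^{\mu\nu},\qquad
\de_\mu\Theta^{\mu\nu}=\eps^{-1}f^{\nu\lambda}J_\lambda+R^\nu .
\end{equation}
The remainders $R^{\mu\nu}$ and $R^\nu$ vanish outside $\supp f$. Each is a real linear function of $\eps\bar w_4W$, with smooth coefficients independent of $\eps$, plus a term $O(\sqrt\eps\,(1+\eps|w|^2))$.
\end{lemma}

\begin{proof}
Let $\Pi=\bar\theta V/\eps-\frac14\overline{f\cdot f}\,f$. By \eqref{w4} and \eqref{pol}, $\Pi=\frac12\eps\bar w_4W+O(\sqrt\eps(1+\eps|w|^2))$. Put $T^\pm(F,F')=F\circ F'\pm(\ii F)\circ(\ii F')$. The usual identities for dual tensors give, for $c\in\CC$,
\[
\TM(V-cf)=\TM(V)-T^+(\bar cV,f)+|c|^2\TM(f),\qquad T^-(cf,f)=-\Re(c\,f\cdot f)\,g .
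\]
Since $G\circ f+(\ii F)\circ(\ii f)=T^+(\bar\gamma V,f)+T^-(\bar\theta V,f)$, the first formula holds with
\[
R^{\mu\nu}=-T^-(\Pi,f)^{\mu\nu}-\tfrac14\eps^2|w_4|^2\,\TM^{\mu\nu}(f).
\]
Both $f$ and $\ii f$ are closed two-forms. Hence $G^{\mu\lambda}\de_\mu f^\nu{}_\lambda=\frac12G^{\mu\lambda}\de^\nu f_{\mu\lambda}=-\Re(G\cdot\de^\nu f)$, and likewise for $\ii F$ and $\ii f$. The field equations then give
\[
\de_\mu\big(G\circ f+(\ii F)\circ(\ii f)\big)^{\mu\nu}=-f^{\nu\lambda}J_\lambda-2\Re(\bar\theta V\cdot\de^\nu f).
\]
As $T$ and $\TM(f)$ are divergence free, the second formula holds with $R^\nu=2\Re(\Pi\cdot\de^\nu f)$.
\end{proof}

The components $\Theta^{0\nu}$ involve only $T^{0\nu}$, $\bD$ and $\bB$, so they take the initial values computed from \eqref{data}. Let us record these values. Near $x_i^0$ we have $f=0$, $\bB^0=0$ and $\Theta^{0l}=0$. The Hessian of $e(\cdot,0)$ is at most $1$, so \eqref{square} gives
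\begin{equation}\label{init1}
\tfrac12|u|^2=e(\bD_C,0)-e_*-\bE_*\cdot(\bD_C-\bD_*)\le\tfrac12|\bD_C-\bD_*|^2\le C\quad\hbox{near }x_i^0,\hbox{ at }t=0 .
\end{equation}
Away from the charges, $(\bD^0,\bB^0)/b=O(\eps)$. The formulas in the proof of Lemma \ref{le:param} give $V=\bD^0+\ii\bB^0+O(\eps)$ and $\gamma=1+O(\eps^2)$. Hence $w\to(\bD_C,\frac12f\cdot f)$, and
\begin{equation}\label{init2}
\Theta\to\TM(\bD_C)\quad\hbox{locally uniformly away from the charges, at }t=0.
\end{equation}
Finally, $0\le\Theta^{00}\le\frac12|\bD_C|^2$ outside $\supp f$.

\subsection{Comoving coordinates and balance laws}

The curves $z_i$ are smooth, because $f$ vanishes near $(0,x_i^0)$. Around each of them we use Fermi coordinates (see \cite{PPV}), and we omit the index $i$ when no confusion can arise. Let $(\dot z,\mathbf e_1,\mathbf e_2,\mathbf e_3)$ be the orthonormal frame which is standard at $\tau=0$ and satisfies $\ddot z=a_l\mathbf e_l$, $\dot{\mathbf e}_l=a_l\dot z$. The point $z(\tau)+y^l\mathbf e_l(\tau)$ has coordinates $(\tau,y)$, and the metric is $-N^2d\tau^2+dy^2$ with $N=1+a\cdot y$. Near $z$, all components refer to this frame. Equation \eqref{lorentz} becomes
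\begin{equation}\label{ma}
Ma(\tau)=q\,\bE_f(\tau,0).
\end{equation}

We glue the proper times into one time function. Let $\psi(r)\in[0,1]$ be smooth and equal to $1$ near $0$, with small support and with $|r\psi'(r)|$ small. Put $s=t+\psi(|y|)(z^0(\tau)-t)$ near each curve, and $s=t$ elsewhere. Since $z^0(\tau)-t=O(|y|)$, the form $ds$ is close to a convex combination of $dt$ and $\dot z^0d\tau$. Hence $\de_ts-|\nabla s|\ge c>0$. Moreover $s=t$ near $t=0$.

We work in the region $0\le s<s_1$. Here $s_1>\sup_{t\le t_*}s$ is so close to $t_*$ that the tubes around the curves are disjoint in this region. We fix $r_0$ such that $\psi=1$ on $[0,2r_0]$ and $f(0,\cdot)=0$ within distance $2r_0$ of each $x_i^0$. For $|y|\le2r_0$, the level sets $\Sigma_s$ of $s$ are the flat slices $\tau=$ const.

Testing $\de_\mu T^{\mu0}=0$ with functions of $s$ shows that the image of the measure $T^{\mu0}\de_\mu s$ under $s$ is a constant multiple of $ds$. Since $T^{\mu0}\de_\mu s\ge cT^{00}$, we can disintegrate $\Lambda_t\,dt$ with respect to $ds$. This defines integrals over $\Sigma_s$ for a.e.\ $s$. In the tubes we write the volume element as $N\,dy\,d\tau$, so that (i) of Definition \ref{def:rel} holds on a.e.\ slice. Statements about slices are meant for a.e.\ $s$.

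\begin{lemma}\label{le:rough}
We have $\int_{\Sigma_s}|w|^2\le C/\eps$.
\end{lemma}

\begin{proof}
Let $\cE(s)=\int_{\Sigma_s}\Theta^{\mu0}\de_\mu s$. The wave has compact support in our region. By Lemma \ref{le:theta}, $\cE\ge c\int_{\Sigma_s}|w|^2-C$ for small $\eps$. Since $|\dot x_i|\le1$, the same lemma gives $|\cE'|\le C/\eps+C\eps\int_{\Sigma_s}|w|^2$. As $\cE(0)\le C/\eps$, Gronwall's lemma applies.
\end{proof}

While the charge stays in its tube, let $\zeta(\tau)$ be its Fermi position, and put
\[
Y=\zeta/\eps .
\]
Its world line is causal, so $|\dot\zeta|\le N\le C$. This is the only pointwise information on the velocity that we shall use. In Fermi coordinates, the second equation of \eqref{theta} reads
\begin{equation}\label{fermi}
\begin{aligned}
\de_\tau\Theta^{00}+\de_l(N\Theta^{l0})+a_l\Theta^{0l}&=\eps^{-1}q\,\bE_f\cdot\dot\zeta\,\delta_\zeta+NR^0,\\
\de_\tau\Theta^{0p}+\de_l(N\Theta^{lp})+a_p\Theta^{00}&=\eps^{-1}q\,(N\bE_f+\dot\zeta\times\bB_f)_p\,\delta_\zeta+NR^p .
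\end{aligned}
\end{equation}
On each slice we also have $\dv\bD=q\delta_\zeta$ and $\dv\bE_f=0$.

Let $\eps\le\vr\le r_0/2$, and consider times at which
\begin{equation}\label{boot}
|\zeta_i|\le\vr/16\qquad\hbox{for all }i .
\end{equation}
By Lemma \ref{le:rough}, Lemma \ref{le:core} applies in the ball $|y-\zeta|<r_0$. It defines $u$, $X$ and $\Xi$ for each charge and each time. By Lemmas \ref{le:theta} and \ref{le:core}(iv), the integral of a remainder $R$ against a $C^1$ function $\varphi$ on this ball is $O(\Xi\|\varphi\|_{C^1})$.

Fix a smooth, radial, nonincreasing $\chi$, equal to $1$ on $B_{1/2}$ and supported in $B_1$, and let $\chi_\vr=\chi(y/\vr)$. The Coulomb energy left outside this cut-off is
\[
m_\vr=\frac12\int(1-\chi_\vr)|\bD_*|^2dy=-\int_0^\infty\chi_\vr'(r)\,\frac{q^2}{8\pi r}\,dr .
\]
We introduce the excess energy, the momentum and the first moment of the particle,
\[
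\cE_\vr=\int\chi_\vr\Theta^{00}dy-m+m_\vr,\qquad (P_\vr)_p=\int\chi_\vr\Theta^{0p}dy,\qquad c_\vr=\int\chi_\vr\,y\,\Theta^{00}dy,
\]
and the fluxes
\[
\Phi_\vr^\nu=\int N\de_l\chi_\vr\,\Theta^{l\nu}dy,\qquad \Phi_\vr=(\Phi_\vr^1,\Phi_\vr^2,\Phi_\vr^3),\qquad \tilde\Phi_\vr=\int Ny\,\de_l\chi_\vr\,\Theta^{l0}dy .
\]
The fluxes are integrals over an annulus, so they are $O_\vr(1+X)$ by Lemma \ref{le:core}(v). For the exterior region, let $\chi_{\rm out}$ be $1-\chi_{\vr/4}$ in each tube and $1$ elsewhere, and put
\[
\cE_{\rm out}=\int_{\Sigma_s}\chi_{\rm out}\Theta^{\mu0}\de_\mu s,\qquad X_{\rm out}=\int_{\Sigma_s}\chi_{\rm out}|w|^2 .
\]

\begin{lemma}\label{le:bal}
As long as \eqref{boot} holds, we have
\begin{align}
\dot\cE_\vr+a\cdot P_\vr&=\Phi_\vr^0+q\,\bE_f(\tau,\zeta)\cdot\dot Y+O_\vr(\Xi),\label{bE}\\
\dot P_\vr+a(\cE_\vr-m_\vr)&=\Phi_\vr+\frac q\eps\big[(N\bE_f)(\tau,\zeta)-\bE_f(\tau,0)\big]+q\,\dot Y\times\bB_f(\tau,\zeta)+O_\vr(\Xi),\label{bP}\\
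\dot c_\vr-P_\vr&=\tilde\Phi_\vr+q\big(\bE_f(\tau,\zeta)\cdot\dot\zeta\big)Y+O\big(\sqrt{\vr X}+\vr X\big)+O_\vr\big(\Xi(1+|Y|)\big),\label{bc}
\end{align}
and
\begin{align}
\cE_\vr&=\frac12\int\chi_\vr(y-\zeta)|u|^2dy+O(\vr)+O_\vr\big(\Xi+|\zeta|X_{\rm out}\big),\label{sE}\\
c_\vr&=MY+\zeta\,\cE_\vr+O\big(\vr+\sqrt{\vr X}+\vr X\big)+O_\vr\big(\Xi+|\zeta|\big).\label{sc}
\end{align}
Moreover $X_{\rm out}\le C(1+|\cE_{\rm out}|)$ and $|\cE_{\rm out}'|\le C_\vr(1+\sum_iX_i)$.
\end{lemma}

\begin{proof}
Testing \eqref{fermi} with $\chi_\vr$ and using \eqref{ma} gives \eqref{bE} and \eqref{bP}. Testing its first line with $\chi_\vr y$ gives \eqref{bc}, once we estimate
\[
\int\chi_\vr\big((a\cdot y)\,\cT^{0p}-y_p\,a_l\cT^{0l}\big)dy .
\]
Now $\cT^{0l}$ is a linear function of $ww^*$ which vanishes on real matrices. So it is bounded by $|ww^*-\kappa^{-1}w_*w_*^T|$. Since $|y|\le|y-\zeta|+\eps|Y|$, parts (ii) and (iii) of Lemma \ref{le:core} give the stated error.

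For \eqref{sE}, recall that $\Theta^{00}=\frac12|w|^2-\omega+R^{00}$. The difference $\chi_\vr(y)-\chi_\vr(y-\zeta)$ is $O_\vr(|\zeta|)$. It is supported where $\chi_{\rm out}=1$ and $|y-\zeta|\ge\vr/4$. We may thus recentre the cut-off and apply Lemma \ref{le:core}(i). We also use $\int(1-\chi_\vr)e_*\,dy=m_\vr+O_\vr(\eps^4)$.

For \eqref{sc}, write $c_\vr=\zeta(m-m_\vr+\cE_\vr)+\int\chi_\vr(y)(y-\zeta)\Theta^{00}dy$. In the last integral, Lemma \ref{le:core}(iii) allows us to replace $\frac12|w|^2$ by $e_*(y-\zeta)$. The resulting integral vanishes by symmetry once the cut-off is recentred.

The last two bounds follow as in Lemma \ref{le:rough}. Indeed $\chi_{\rm out}$ vanishes near the charges, the remainders have bounded mass, and Lemma \ref{le:core}(v) controls $w$ on the support of $d\chi_{\rm out}$.
\end{proof}

Lemma \ref{le:core} also applies to the data, so \eqref{sE} and \eqref{sc} hold for the initial values. By \eqref{init1},
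\begin{equation}\label{init3}
Y(0)=0,\qquad P_\vr(0)=0,\qquad \limsup_{\eps\to0}\big(|\cE_\vr(0)|+|c_\vr(0)|\big)\le C\sqrt\vr .
\end{equation}

\subsection{Uniform bounds}

The following proposition already contains the Lorentz force law, with an error $O(\eps)$.

\begin{proposition}\label{pr:bound}
For small $\eps$, the charges stay in their tubes for $0\le s<s_1$, and $X_i+|Y_i|\le C$. For each fixed $\vr$, the quantities $X_{\rm out}$, $\cE_\vr$, $P_\vr$, $c_\vr$ and $\dot c_\vr$ are bounded uniformly as $\eps\to0$.
\end{proposition}

\begin{proof}
We argue on the maximal interval on which \eqref{boot} holds. Let
\[
Q=1+|\cE_{\rm out}|+\sum_i\Big(|\cE_\vr-Ma\cdot Y|+|P_\vr-qY\times\bB_f(\tau,0)|+|c_\vr|\Big).
\]
Then $X_{\rm out}\le CQ$. By \eqref{sE}, \eqref{sc}, Lemma \ref{le:core}(v) and the bound $\Xi\le C$, each charge satisfies
\[
|\cE_\vr-X|\le C_\vr Q,\qquad |c_\vr-MY|\le C\vr X+C_\vr Q .
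\]
Consequently
\[
X\le|\cE_\vr-Ma\cdot Y|+M|a||Y|+C_\vr Q\le C\vr X+C_\vr Q,
\]
with $C$ independent of $\vr$. We fix $\vr$ such that $C\vr\le1/2$. Then $X+|Y|+|\cE_\vr|+|P_\vr|\le C_\vr Q$.

Since $|\dot\zeta|\le C$, we have $|f(\tau,\zeta)-f(\tau,0)|\,|\dot Y|\le C|Y|$. So, by \eqref{ma}, the terms with $\dot Y$ in \eqref{bE} and \eqref{bP} are the derivatives of $Ma\cdot Y$ and $qY\times\bB_f(\tau,0)$, up to $O(|Y|)$. Lemma \ref{le:bal} now gives $|Q'|\le C_\vr Q$. Since $Q(0)$ is bounded, so is $Q$. In particular $|\zeta|\le C\eps$, and \eqref{boot} persists up to $s_1$ when $\eps$ is small.

Changing $\vr$ modifies the quantities by integrals over annuli, which are bounded by Lemma \ref{le:core}(v). The bound on $\dot c_\vr$ then follows from \eqref{bc}.
\end{proof}

\subsection{Passage to the limit}

Let $F_{\rm ret}=\sum_iF_i$, which is smooth away from the curves $z_i$. We recall its classical expansion near one of them (\cite{D38}, see also \cite{PPV}). With $r=|y|$ and $n=y/r$, its magnetic part is $O(1)$ and its electric part is
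\[
\frac q{4\pi}\Big(\frac n{r^2}-\frac{a+(a\cdot n)n}{2r}\Big)+\bE_{\rm odd}(\tau,n)+\bE_R(\tau)+O(r),\qquad
\bE_R=\frac{q}{6\pi}\dot a+\sum_{j\ne i}\Re F_j(\tau,0).
\]
Here $\bE_{\rm odd}$ is bounded and odd in $n$. Substituting in $\TM$, and noting that odd terms integrate to zero, gives Dirac's formulas
\begin{equation}\label{dirac}
\TM^{l0}(F_{\rm ret})\,n_l=O(1/r),\qquad
\int_{|y|=r}N\,\TM^{lp}(F_{\rm ret})\,n_l\,dS=\Big(\frac{q^2}{8\pi r}\,a-q\,\bE_R\Big)_p+O(r).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:LD}]
We take a sequence $\eps\to0$ and pass to subsequences freely, since the limits will be unique. By Proposition \ref{pr:bound}, $\Xi\to0$ uniformly.

\medbreak
\noindent{\it Step 1: convergence of $Y$.} By \eqref{sc}, $|c_\vr-MY|\le C\sqrt\vr+o(1)$ for each $\vr$, and $c_\vr$ is uniformly Lipschitz. By the Arzel\`a-Ascoli theorem and a diagonal argument, $Y$ converges uniformly to a continuous function $Y_0$ with $Y_0(0)=0$.

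On the other hand, $\dot\zeta\wto0$ weakly$^*$ in $L^\infty$. The functions $\eps^{-1}(f(\tau,\zeta)-f(\tau,0))$ and $f(\tau,\zeta)\otimes Y$ converge uniformly, so their products with $\dot\zeta$ tend weakly to zero. Hence the terms containing $f$ in \eqref{bE}, \eqref{bP} and \eqref{bc} converge in distributions to
\begin{equation}\label{src}
Ma\cdot\dot Y_0,\qquad q\,(Y_0\cdot\nabla)(N\bE_f)(\tau,0)+q\,\dot Y_0\times\bB_f(\tau,0),\qquad 0,
\end{equation}
respectively.

\medbreak
\noindent{\it Step 2: the weak limit of the field.} By Lemma \ref{le:core}(v) and Proposition \ref{pr:bound}, $\bar\gamma w$ has locally bounded mass. By \eqref{FG} and Lemma \ref{le:rough}, the fields $F-f/\eps$, $G-f/\eps$ and $\bar\gamma W$ have a common weak limit. It solves the linear Maxwell equations, with the current of the curves $z_i$ and the initial value $\bD_C$. By uniqueness, it is $F_{\rm ret}$. Together with \eqref{w4}, this gives
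\[
\bar\gamma w\wto w_0:=\big(F_{\rm ret},\tfrac12f\cdot f\big),\qquad \cT(w_0)+\omega g=\TM(F_{\rm ret}).
\]

Away from the curves, let $\cD$ be the weak limit of $\cT(w-\gamma w_0)$. It is a symmetric tensor of measures which satisfies the dominant energy condition. Since $|\gamma|^2\to1$, we have $\bar\gamma(w-\gamma w_0)\wto0$, so cross terms disappear in the limit. The remainders in \eqref{theta} also tend to zero there. Therefore
\begin{equation}\label{defect}
\Theta\wto\TM(F_{\rm ret})+\cD\qquad\hbox{away from the curves}.
\end{equation}
By \eqref{theta} and \eqref{init2}, $\cD$ is divergence free there and has zero initial value. That is,
\begin{equation}\label{divD}
\int\cD^{\mu\nu}\de_\mu\varphi_\nu=0
\end{equation}
for every $C^1$ field $\varphi$ whose support is compact in $\{0\le s<s_1\}$ and avoids the curves.

In each tube, the measures $\frac12|u|^2dy\,d\tau$ converge to a finite measure. Its part on the axis has the form $\iota(\tau)\,d\tau$ with $0\le\iota\le C$. This is the internal energy of the particle. Off the axis, $u-(w-\gamma w_0)-\gamma(w_0-(\bD_*,0))\to0$ locally in $L^2$, so the limit equals $\cD^{00}+\frac12|w_0-(\bD_*,0)|^2$. In particular $\cD$ has finite total mass.

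\medbreak
\noindent{\it Step 3: the limit of the balance laws.} We extend $\cE_\vr$, $P_\vr$, $c_\vr$, $Y$ and all other terms of \eqref{bE}--\eqref{bc} by zero to $\tau<0$. We let first $\eps\to0$ and then $\vr\to0$ along a sequence, in the sense of distributions in $\tau$. By \eqref{init3}, the jumps at $\tau=0$ disappear in this limit. From \eqref{sE} and \eqref{sc},
\[
\cE_\vr\to\iota,\qquad c_\vr\to MY_0 .
\]
Next, $\tilde\Phi_\vr\to0$ by \eqref{defect} and \eqref{dirac}, because $|y||\nabla\chi_\vr|\le C$ and the mass of $\cD$ in $\{0<|y|\le\vr\}$ tends to zero. So \eqref{bc} gives
\begin{equation}\label{limP}
P_\vr\to M\dot Y_0 .
\end{equation}
In \eqref{bE}, the limit of $a\cdot P_\vr$ cancels the work term found in \eqref{src}. The Maxwell part of $\Phi^0_\vr$ tends to zero by \eqref{dirac}. What remains is
\begin{equation}\label{iota}
\dot\iota=\lim_{\vr\to0}\int N\de_l\chi_\vr\,\cD^{l0}dy .
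\end{equation}

\medbreak
\noindent{\it Step 4: we have $\cD=0$ and $\iota=0$.} Let $\Upsilon$ be a smooth future timelike vector field, equal to $\dot z_i(\tau)$ for $|y|\le r_0$ in the $i$-th tube and to $\de_t$ for large $|x|$. By the dominant energy condition, the measure $\mathcal J=-\cD^{\mu\nu}\Upsilon_\nu\,\de_\mu s$ satisfies $|\cD|\le C\mathcal J$. We take $\varphi_\nu=\phi(s)(1-\sum_i\chi_\vr)\Upsilon_\nu$ in \eqref{divD}, with $\phi\ge0$ vanishing near $s_1$. This is allowed because $\cD$ has finite mass. Letting $\vr\to0$ and using \eqref{iota}, we find
\[
-\int\phi'(s)\,d\mathcal J-\sum_i\int\phi'(s)\,\iota_i\,ds=-\int\phi\,\cD^{\mu\nu}\de_\mu\Upsilon_\nu\le C_1\int\phi\,d\mathcal J .
\]
Choose $\phi=(s_2-s)_+^2\exp(-2C_1s)$ with $s_2<s_1$. Then $-\phi'\ge2C_1\phi$, which forces $\mathcal J=0$ and $\iota_i=0$ for $s<s_2$. As $s_2$ is arbitrary, the claim follows.

In particular $w-\gamma w_0\to0$ locally in $L^2$ away from the curves. By \eqref{FG}, this proves the assertion of the theorem on the fields.

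\medbreak
\noindent{\it Step 5: the equation of motion.} By \eqref{defect}, \eqref{dirac} and Step 4, the limit of $\Phi_\vr$ as $\eps\to0$ is $-m_\vr a+q\bE_R+O(\vr)$. The divergent term $-m_\vr a$ thus occurs on both sides of \eqref{bP} and cancels. Using \eqref{src}, \eqref{limP} and $\iota=0$, we obtain
\begin{equation}\label{ode}
M\ddot Y_0=q\big[(Y_0\cdot\nabla)(N\bE_f)+\dot Y_0\times\bB_f+\bE_R\big]\quad\hbox{at }y=0,\qquad Y_0(0)=\dot Y_0(0)=0 .
\end{equation}
The initial conditions hold because the equation is satisfied across $\tau=0$, with $Y_0$ and $\bE_R$ extended by zero.

Finally, after multiplication by $\eps$, equation \eqref{LD} depends smoothly on $\eps$ and reduces to \eqref{lorentz} at $\eps=0$. So the Fermi position of $\hat z$ is $\hat\zeta=\eps\hat Y+O(\eps^2)$ in $C^2$. Its tangent vector is $(N,d\hat\zeta/d\tau)$, and its four-velocity is $(1,\eps\,d\hat Y/d\tau)+O(\eps^2)$. The last two tensors in \eqref{LD} have electric part $\bE_R+O(\eps)$. Hence the spatial part of \eqref{LD} is
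\[
M\Big(a+\eps\frac{d^2\hat Y}{d\tau^2}\Big)=q\Big[(N\bE_f)(\tau,\hat\zeta)+\eps\frac{d\hat Y}{d\tau}\times\bB_f(\tau,0)+\eps\,\bE_R\Big]+O(\eps^2).
\]
Thus $\hat Y$ solves \eqref{ode}, so $\hat Y=Y_0$ and $\zeta-\hat\zeta=o(\eps)$ uniformly. Every point $(t,x_i^\eps(t))$ with $t\le t_*$ is therefore within $o(\eps)$ of the graph of $\hat x_i^\eps$. Since $\hat x^\eps_i$ is $1$-Lipschitz, the proof is complete.
\end{proof}

\section{The slow motion of $k$ point charges}\label{se:slow}

Here $f=0$, so that $T=\cT(w)$, and we use the ordinary slices $t=$ const. Differentiating \eqref{mass} with respect to $q$ gives $\int\bE_*\cdot\bD_*\,dx=\frac32m$. Hence, for every unit vector $n$,
\begin{equation}\label{virial}
\eps\int_{\R^3}\kappa^{-1}|n\times\bE_*|^2dx=\frac23\,\eps\int_{\R^3}\bE_*\cdot\bD_*\,dx=M .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:NC}]
We regard all quantities as functions of $s=\sqrt\eps\,t$, and put $\mathcal H_0=\mathcal H(x^0,v)$. Fix $r_0>0$ such that $|\xi_i-\xi_j|\ge4r_0$ on $[0,s_*]$ for $i\ne j$. Let $[0,s_\eps]$ be the largest subinterval of $[0,s_*]$ starting at $0$ on which $|x_i^\eps-\xi_i|\le r_0/8$ for all $i$. There, by conservation of energy, Lemma \ref{le:core} applies in the disjoint balls $|x-x_i^\eps|<r_0$.

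For $\vr\le r_0$, let $\Omega_\vr$ be the set of points at distance at least $\vr$ from all the charges. By \eqref{prep}, Lemma \ref{le:core}(i) and $e_*\le\frac12|\bD_*|^2$,
\begin{equation}\label{en}
\frac12\sum_i\int_{|x-x_i^\eps|<\vr}|u_i|^2dx+\frac12\int_{\Omega_\vr}|w|^2dx\le\mathcal H_0+\sum_i\frac{q_i^2}{8\pi\vr}+o(1).
\end{equation}
In particular $X_i\le C$ and $\Xi_i\to0$.

\medbreak
\noindent{\it Step 1: compactness.} Let $\chi_i=\chi_{r_0/2}(x-\xi_i(s))$, and put
\[
c_i=\eps\int\chi_i\,x\,T^{00}dx,\qquad P_i=\sqrt\eps\int\chi_i\,\bP\,dx,\qquad\hbox{where }\bP=(T^{0l}).
\]
By Lemma \ref{le:core}(ii), $c_i=M_ix_i^\eps+o(1)$. The energy on the support of $\nabla\chi_i$ is bounded by \eqref{en}. So the conservation laws give
\begin{equation}\label{newton}
c_i'=P_i+O(\sqrt\eps),\qquad (P_i')_p=\int\de_l\chi_i\,T^{lp}dx+O(\sqrt\eps)=O(1).
\end{equation}
Moreover $P_i(0)\to M_iv_i$. It follows that, along a subsequence, $s_\eps\to s_0>0$ and $x_i^\eps\to\tilde\xi_i$, $P_i\to M_i\tilde\xi_i'$ uniformly. The limit $\tilde\xi$ belongs to $C^{1,1}([0,s_0])$ and has the same initial position and velocity as $\xi$.

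\medbreak
\noindent{\it Step 2: the force.} As in Section \ref{se:wave}, the fields $F$, $G$ and $\bar\gamma W$ have a common weak limit in the variables $(s,x)$, and $\bar\gamma w_4\to0$. By \eqref{en}, the limit is square integrable away from the charges. In the field equations, the time derivatives carry a factor $\sqrt\eps$. The velocities $dx_i^\eps/dt=\sqrt\eps\,dx_i^\eps/ds$ are bounded and tend weakly$^*$ to zero. So the limit is curl free and has divergence $\sum_iq_i\delta_{\tilde\xi_i(s)}$. By Liouville's theorem, it is the Coulomb field $\bD_C$ of the configuration $\tilde\xi(s)$.

As in \eqref{defect}, we deduce that $T\wto\TM(\bD_C)+\cD$ away from the trajectories, with $|\cD^{\mu\nu}|\le\cD^{00}$. The Maxwell stress in \eqref{newton} gives the Coulomb force. If $d(s)$ denotes the mass of $\cD^{00}$ at time $s$, then
\begin{equation}\label{force}
|M_i\tilde\xi_i''+\nabla_i\mathcal V(\tilde\xi)|\le C\,d(s)\qquad\hbox{for a.e.\ }s.
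\end{equation}

\medbreak
\noindent{\it Step 3: the kinetic energy.} Near a charge, $\bP=\frac12\Im(\bar V\times V)$ and $|V-\beta\bE_*|\le|u|$. Hence $|n\cdot\bP|\le|\beta|\,|n\times\bE_*|\,|u|+|u|^2$ for every unit vector $n$. By the Cauchy-Schwarz inequality, Lemma \ref{le:core}(ii) and \eqref{virial}, for each fixed $\vr\le r_0/8$,
\[
\frac{|P_i|^2}{2M_i}\le\frac12\int_{|x-x_i^\eps|<\vr}|u_i|^2dx+o(1).
\]
We insert this in \eqref{en}, integrate against a nonnegative function of $s$, and let $\eps\to0$ and then $\vr\to0$. Since $\frac12\int_{\Omega_\vr}|\bD_C|^2dx-\sum_iq_i^2/(8\pi\vr)\to\mathcal V(\tilde\xi)$, we obtain
\[
0\le d(s)\le\mathcal H_0-\mathcal H(\tilde\xi(s),\tilde\xi'(s))=:\mathcal G(s).
\]
The function $\mathcal G$ is Lipschitz and $\mathcal G(0)=0$. By \eqref{force}, $|\mathcal G'|\le Cd\le C\mathcal G$. So $\mathcal G=0$ and $d=0$. Then \eqref{force} shows that $\tilde\xi=\xi$ on $[0,s_0]$. By the definition of $s_\eps$, this forces $s_\eps=s_*$ for small $\eps$, and the theorem follows.
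\end{proof}

\begin{remark}\label{rem:data}
Conditions \eqref{prep} hold for $\bD^0=\bD_C$ and $\bB^0=\sqrt\eps\sum_iv_i\times\bE_{*,i}$, where $\bE_{*,i}$ is Born's field centred at $x_i^0$. Indeed $\dv\bB^0=0$, and
\[
e(\bD,\bB)\le e(\bD,0)+\tfrac12|\bB|^2\sqrt{1+|\bD|^2/b^2}.
\]
Using \eqref{init1} in small balls around the charges and $e(\bD,0)\le\frac12|\bD|^2$ outside them, we see that the first term has integral at most $\sum_im_i+\mathcal V(x^0)+o(1)$. By \eqref{virial}, the integral of the second tends to $\frac12\sum_iM_i|v_i|^2$, and $\eps\,\bD_*\times(v\times\bE_*)\to Mv\,\delta_0$.

When all $v_i=0$, one may also start from the electrostatic minimizer of \cite{BDP}, whenever it is a weak solution. By convexity, its energy does not exceed that of $\bD_C$.
\end{remark}

\section{Final comments}

Theorems \ref{th:LD} and \ref{th:NC} hold for every relaxed solution with the given data. A classical or weak solution of \eqref{MBI} on a closed time interval can be continued, as a relaxed solution, by applying Theorem \ref{th:ex} to its final state. The two theorems therefore describe such a solution for as long as it exists within their time ranges.

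We have not proved that, for fixed $b$, relaxed solutions are unique or are given by functions near the charges. In the setting of Theorem \ref{th:LD}, the proof shows that oscillations and concentrations away from the charges carry energy $o(1)$, and that any two solutions have the same world lines up to $o(\eps)$. We also do not describe collisions, or the longer times over which the radiated energy becomes comparable with the kinetic energy.

\end{document}
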